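\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\PP}{\mathbf P}
\newcommand{\CC}{\mathbf C}
\newcommand{\NN}{\mathbf N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[An approximate complete intersection theorem]{An approximate complete intersection theorem for smooth varieties of small codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\subset\PP^{n+c}$ be a smooth complex variety of dimension $n$ and degree $d$. Hartshorne's conjecture predicts that $X$ is a complete intersection when $n$ is large with respect to $c$. We prove an approximate form of this statement, uniformly in the degree: if $n\geq n_0(c,m,\eps)$, then the general $m$-dimensional linear section of $X$ is a component of an intersection of $c$ hypersurfaces whose degrees have product at most $(1+\eps)d$. Furthermore, up to a relative error $\eps$, the Hilbert function of $X$ is that of a complete intersection, and the general curve section of $X$ attains the speciality bound proposed by Di Gennaro and Franco. The main tool is a characterization of complete intersections by the slopes of the normal bundle, with a stability estimate.
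\end{abstract}

\maketitle

Let $X\subset\PP^{n+c}$ be a smooth irreducible complex projective variety of dimension $n$, codimension $c\geq1$ and degree $d$. In \cite{H} Hartshorne conjectures that $X$ is a complete intersection as soon as $n>2c$. Even for $c=2$, no bound on $n$ depending only on $c$ is known to be sufficient. When the degree is fixed as well, one has the following classical result (\cite[Theorem 3.3]{H}, \cite{B}; see \cite{ESS} for arbitrary fields):

\begin{thmA}
Given $c$ and $d$, there is an integer $n_0$ such that every smooth variety $X\subset\PP^{n+c}$ of degree $d$ and dimension $n\geq n_0$ is a complete intersection.
\end{thmA}

Our aim is to remove the dependence on $d$, at the price of an arbitrarily small relative error. We write $h_X$ for the Hilbert function of $X$. For an integral curve $C\subset\PP^{c+1}$, we write $e(C)=\max\{t: H^0(C,\omega_C(-t))\neq0\}$ for the speciality index, and $s_i$ for the least degree of an integral $i$-dimensional variety containing $C$. Thus $s_1=\deg C$ and $s_{c+1}=1$.

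\begin{thmB}
Given integers $c,m\geq1$ and a real number $\eps>0$, there is an effectively computable integer $n_0=n_0(c,m,\eps)$ with the following property. Let $X\subset\PP^{n+c}$ be a smooth variety of dimension $n\geq n_0$ and of any degree $d$. Then there are integers $1\leq a_1\leq\dots\leq a_c$ with
$$
d\leq a_1\cdots a_c\leq(1+\eps)d,
$$
such that:

\smallskip
$(i)$ the general $m$-dimensional linear section $Y\subset\PP^{m+c}$ of $X$ lies on hypersurfaces $F_1,\dots,F_c$ of degrees $a_1,\dots,a_c$ which meet transversally at the general point of $Y$. Hence $Y$ is a component of $F_1\cap\dots\cap F_c$, and the degrees of all the other irreducible components add up to at most $\eps d$;

\smallskip
$(ii)$ if $h_a$ is the Hilbert function of a complete intersection of type $(a_1,\dots,a_c)$ in $\PP^{n+c}$, then for every integer $t$
$$
(1-\eps)h_a(t)\leq h_X(t)\leq h^0(X,\cO_X(t))\leq(1+\eps)h_a(t);
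$$

$(iii)$ the general curve section $C\subset\PP^{c+1}$ of $X$ satisfies $\frac{a_{c+1-i}}{1+\eps}\leq\frac{s_i}{s_{i+1}}\leq a_{c+1-i}$ for $i=1,\dots,c$, and
$$
\frac1{1+\eps}\sum_{i=1}^c\frac{s_i}{s_{i+1}}\ \leq\ e(C)+c+2\ \leq\ (1+\eps)\sum_{i=1}^c\frac{s_i}{s_{i+1}}.
$$
\end{thmB}

An explicit $n_0$ for $(i)$ and $(iii)$ is given in Remark $(i)$ at the end of the paper. Taking $\eps<1/d$ one recovers Theorem A. We do not prove Hartshorne's conjecture itself; see Remark $(iii)$.

Theorem A has been improved and varied in many ways; see for instance \cite{R}, \cite{HS}, \cite{BEL}, \cite{EF}, \cite{EFG} and the recent preprint \cite{P}. As far as we know, all such criteria need some hypothesis on the degree, on the canonical class or on the equations of $X$. The theorems of Barth, Larsen and Zak (see \cite[Chapter 3]{L}) need none, but they concern topology and linear normality, and do not produce equations. In another direction, \emph{every} variety in $\PP^r$ is a component of an intersection as in $(i)$, with $1+\eps$ replaced by a constant depending on $r$ (\cite{CP}, \cite{W}). That constant cannot be taken close to $1$; see Remark $(ii)$.

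Property $(iii)$ is related to the speciality theorem. For an integral curve in $\PP^r$ consider the inequality
\begin{equation}\label{spec}
e(C)+r+1\leq\frac{s_1}{s_2}+\dots+\frac{s_{r-2}}{s_{r-1}}+s_{r-1}.
\end{equation}
For $r=3$ it is due to Gruson and Peskine \cite{GP}. Di Gennaro and Franco \cite{DF} establish it for $r\leq5$ and rapidly decreasing $s_i$, and propose it for all $r$. In the cases they treat, equality characterizes complete intersections. Theorem B shows that \eqref{spec} is almost an equality for every curve which is a general section of a smooth variety of large dimension. The proof does not use \eqref{spec}.

Our method is to compare the degree with the slopes of the normal bundle. Let $Y\subset\PP^r$ be a smooth variety of dimension $m\geq1$, codimension $c\geq 1$ and degree $d$, with hyperplane class $H$ and normal bundle $N$. We normalize the slope of a torsion-free sheaf $\cF$ on $Y$ as $c_1(\cF)H^{m-1}/(d\rk\cF)$, so that $\cO_Y(a)$ has slope $a$. Let
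$$
0=\cF_0\subset\cF_1\subset\dots\subset\cF_l=N^*,\qquad \cG_b=\cF_b/\cF_{b-1},
$$
be the Harder--Narasimhan filtration of the conormal bundle. Let $-\mu_1\geq\dots\geq-\mu_c$ be the slopes of the $\cG_b$, each repeated according to its rank. Since $N(-1)$ is globally generated, $\mu_1\geq1$. We put
$$
\theta(Y)=\frac{d}{\mu_1\cdots\mu_c}.
$$
The first of the next two results says that $\theta(Y)-1$ controls the distance of $Y$ from being a complete intersection. It holds in every dimension, in particular for curves, and its estimates depend neither on $d$ nor on the ratios between the $\mu_k$.

\begin{proposition}\label{p1}
Let $Y\subset\PP^r$ be as above, and put
$$
\theta=\theta(Y),\qquad \delta=(1-1/\theta)^{1/r},\qquad \eta=(1+4c\delta)^c-1.
$$

$(i)$ One has $\theta\geq1$, with equality if and only if $Y$ is a complete intersection.

\smallskip
$(ii)$ If $\eta<1$, then $Y$ lies on hypersurfaces $F_1,\dots,F_c$ which meet transversally at its general point, and whose degrees $a_1\leq\dots\leq a_c$ satisfy
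\begin{equation}\label{ak}
\mu_k\leq a_k\leq\frac{\mu_k}{1-\eta^{1/r}}.
\end{equation}

$(iii)$ For every $\eps>0$ there is an effectively computable $\theta_0=\theta_0(r,\eps)>1$ such that, if $\theta\leq\theta_0$, then $\eta<1$ and
$$
(1-\eps)h_a(t)\leq h_Y(t)\leq h^0(Y,\cO_Y(t))\leq(1+\eps)h_a(t)
$$
for all $t$. Here $h_a$ is the Hilbert function of a complete intersection in $\PP^r$ whose type satisfies \eqref{ak}.
\end{proposition}

\begin{proposition}\label{p2}
Let $X\subset\PP^{n+c}$ be a smooth variety of dimension $n\geq c$. Then
$$
\theta(X)\leq(n+1)^{2c^3/n}.
$$
\end{proposition}

The inequality $\theta\geq1$ comes from a familiar count of sections on the formal neighbourhood of $Y$ (compare \cite{Bo}). We organize this count by initial exponents, as in the theory of Newton--Okounkov bodies; for their relation with slopes see \cite{Mo}. By itself the count only gives hypersurfaces of very large degree and very large multiplicity along $Y$. To reach multiplicity one we apply it to the Frobenius thickening of $Y$ modulo a large prime $p$. The limit $p\to\infty$ is used in a similar way in Hilbert--Kunz theory \cite{BLM}, and Frobenius is used in \cite{HaS} to lower multiplicities at finite sets of points. Proposition \ref{p2} rests on the self-intersection formula and on Schubert calculus. It extends the use of positivity of Segre classes made in codimension two in \cite{HS} and \cite{EFG}.

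\bigskip

We first deduce Theorem B from the two propositions.

Property $(i)$ passes from $Y$ to its general linear sections, so we may assume $m\geq2c$. Put $r=m+c$ and take $n\geq m+2$. We use the following theorem of Maruyama \cite[Theorem 3.1]{M}: on a smooth projective variety with a very ample divisor $H$, a slope semistable torsion-free sheaf whose rank is less than the dimension of the variety restricts to a slope semistable sheaf on a general member of $|H|$. The smooth linear sections of $X$ of dimension $>2c$ are linearly normal by Zak's theorem, so for them the members of $|H|$ are the hyperplane sections. Apply Maruyama's theorem repeatedly to the Harder--Narasimhan factors of the conormal bundle. We find that $X$ and its general section $Y\subset\PP^r$ have the same slopes $\mu_k$. Therefore
$$
1\leq\theta(Y)=\theta(X)\leq(n+1)^{2c^3/n}.
$$
The right side tends to $1$ as $n\to\infty$, while $r$ stays fixed. So for $n\geq n_0(c,m,\eps)$ Proposition \ref{p1} applies to $Y$, including part $(iii)$, and \eqref{ak} gives
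\begin{equation}\label{prod}
\mu_k\leq a_k,\qquad a_1\cdots a_c\leq(1+\eps)\mu_1\cdots\mu_c\leq(1+\eps)d.
\end{equation}
Only finitely many types $(a_1,\dots,a_c)$ can occur as $Y$ varies, and the existence of the $F_k$ is a constructible condition. Hence one type works for the general $Y$. By the refined B\'ezout theorem \cite[Example 12.3.1]{F}, the degrees of the irreducible components of $F_1\cap\dots\cap F_c$, of all dimensions, add up to at most $a_1\cdots a_c$. This gives $d\leq a_1\cdots a_c$ and $(i)$.

If $Z'$ is a general hyperplane section of a variety $Z$, then
$$
h_Z(t)\geq\sum_{s\leq t}h_{Z'}(s),\qquad h^0(Z,\cO_Z(t))\leq\sum_{s\leq t}h^0(Z',\cO_{Z'}(s)).
$$
The first inequality is an equality for complete intersections. So $(ii)$ follows from Proposition \ref{p1}$(iii)$ by summing $n-m$ times.

As for $(iii)$, the curve $C$ lies on hypersurfaces $F_1,\dots,F_c$ of $\PP^{c+1}$ of degrees $a_1,\dots,a_c$, transversal at its general point. Let $k=c+1-i$, and let $V\supset C$ be an integral variety of dimension $i+1$ and degree $s_{i+1}$. As $V$ has codimension $k-1$, one of $F_1,\dots,F_k$ does not contain $V$. Intersecting with it we obtain $s_i\leq a_ks_{i+1}$. The product of the ratios $s_i/s_{i+1}$ is $d$. So by \eqref{prod} both $s_i/s_{i+1}$ and $\mu_k$ lie between $a_k/(1+\eps)$ and $a_k$. Finally $\omega_X$ is a power of $\cO_X(1)$ by the Barth--Larsen theorem. Hence $\omega_C=\cO_C(e(C))$, and adjunction gives $e(C)+c+2=\mu_1+\dots+\mu_c$. Theorem B follows.

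\bigskip

Next we prove Proposition \ref{p1}. Let $S=\CC[X_0,\dots,X_r]$, and let $I\subset S$ and $\cI\subset\cO=\cO_{\PP^r}$ be the ideals of $Y$.

By the Mehta--Ramanathan theorem \cite[Theorem 7.2.1]{HL} there are forms $g_1,\dots,g_{m-1}$, of degrees $q_1,\dots,q_{m-1}$, with the following properties. Each $Y_i=Y\cap\{g_1=\dots=g_i=0\}$ is smooth and irreducible of dimension $m-i$. The sheaves $\cG_b$ are locally free along the curve $\Gamma=Y_{m-1}$, and their restrictions to $\Gamma$ are semistable. (If $m=1$ then $\Gamma=Y$.) Put $d'=\deg\Gamma=dq_1\cdots q_{m-1}$.

Fix a point $y\in\Gamma$, with $X_0(y)\neq0$ say, and identify $S_T$ with the space of polynomials of degree $\leq T$ on the chart $X_0\neq0$. Divide $\{1,\dots,c\}$ into consecutive blocks $J_1,\dots,J_l$, with $|J_b|=\rk\cG_b$. Choose polynomials $x_1,\dots,x_c$ generating $\cI_y$ such that, for each $b$, the classes of the $x_i$ with $i\in J_1\cup\dots\cup J_b$ form a basis of $\cF_b$ at $y$. Put $z_i=g_i$, and let $w$ be a polynomial which is a local parameter on $\Gamma$ at $y$. The completed local ring of $\PP^r$ at $y$ is then $\widehat\cO=\CC[[x,z,w]]$.

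For $\alpha\in\NN^c$ put $|\alpha|=\sum\alpha_i$, $|\alpha|_b=\sum_{i\in J_b}\alpha_i$ and $\|\alpha\|=(|\alpha|_l,\dots,|\alpha|_1)$. We order the monomials $x^\alpha z^\beta w^\gamma$ by comparing lexicographically the vectors
$$
(\,|\alpha|,\ \beta,\ -\|\alpha\|,\ \gamma,\ \alpha\,).
$$
This is a well-ordering, compatible with multiplication. For $0\neq f\in\widehat\cO$, let $\ini(f)=(\alpha,\beta,\gamma)$ be the exponent of the least monomial occurring in $f$. We call $\alpha$ the \emph{$x$-exponent} of $f$. The number of initial exponents of a finite dimensional space of series equals its dimension. Define
$$
\ell(\alpha,\beta,\gamma)=\sum_i\mu_i\alpha_i+\sum_iq_i\beta_i+\frac\gamma{d'}.
$$

\begin{lemma}\label{l1}
If $0\neq f\in S_T$, then $\ell(\ini(f))\leq T$.
\end{lemma}

\begin{proof}
Let $\ini(f)=(\alpha,\beta,\gamma)$ and $j=|\alpha|$. Then $f$ vanishes to order exactly $j$ along $Y$, and defines a nonzero section of $S^jN^*(T)$. Divide this section by $g_1^{\beta_1}$ and restrict it to $Y_1$, then divide by $g_2^{\beta_2}$ and restrict to $Y_2$, and so on. We arrive at a nonzero section of $S^jN^*|_\Gamma(T')$, where $T'=T-\sum q_i\beta_i$.

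The filtration of $N^*|_\Gamma$ induces a filtration of $S^jN^*|_\Gamma$ by subbundles. Near $y$, each step is spanned by the monomials $x^{\alpha'}$ whose vector $\|\alpha'\|$ is lexicographically at most a given vector. By the definition of the order, our section belongs to the step indexed by $\|\alpha\|$. Its image in the graded piece
\begin{equation}\label{piece}
\Big(\bigotimes_bS^{|\alpha|_b}\cG_b|_\Gamma\Big)(T')
\end{equation}
is nonzero and vanishes to order $\gamma$ at $y$. In characteristic zero the bundle \eqref{piece} is semistable \cite[\S6.4]{L}. Its degree divided by its rank is $d'(T'-\sum\mu_i\alpha_i)$, so this number is at least $\gamma$.
\end{proof}

As $T\to\infty$, the number of exponents with $\ell\leq T$ is asymptotic to $\theta T^r/r!$, whereas $\dim S_T\sim T^r/r!$. Hence $\theta\geq1$. From now on we assume $\eta<1$. Then $\delta<1/4$, and we fix $\delta'$ with $\delta<\delta'<1/4$.

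We need polynomials whose $x$-exponents are close to the coordinate axes. Counting alone is not enough for this when the $\mu_k$ have very different sizes, and we shall also have to differentiate.

\begin{lemma}\label{l2}
For each $k=1,\dots,c$ there is a polynomial $G_k$ whose $x$-exponent $\alpha^k$ has $k$-th entry $A_k>0$, and such that
$$
\alpha^k_i=0\ \ (i<k),\qquad \alpha^k_i\leq2\delta'A_k\ \ (i>k),\qquad \deg G_k\leq(1+3\delta')\mu_kA_k.
$$
\end{lemma}

\begin{proof}
The number of exponents with $\ell\leq T$ and $\mu_k\alpha_k<(1-\delta')T$ is asymptotic to $\theta(1-\delta'^{\,r})T^r/r!$, and $\theta(1-\delta'^{\,r})<1$. So for all large $T$ there is $f\in S_T$, with $\ini(f)=(\alpha,\beta,\gamma)$, such that $\mu_k\alpha_k\geq(1-\delta')T$. By Lemma \ref{l1} we have $\gamma\leq\delta'd'T$, and $\alpha_i\leq\delta'T/\mu_i\leq2\delta'\alpha_k$ for $i>k$. It remains to remove $\alpha'=(\alpha_1,\dots,\alpha_{k-1},0,\dots,0)$ from $\alpha$.

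Put $j=|\alpha|$ and $j'=|\alpha'|$. Denote by $\partial^\nu$ the partial derivatives in the affine coordinates of the chart, and by $\partial_x^\rho$ those in the formal coordinates $x$. Up to an operator of lower order we have $\partial_x^{\alpha'}=\sum_{|\nu|=j'}\widehat\xi_\nu\partial^\nu$, with $\widehat\xi_\nu\in\widehat\cO$. The map $S_u\to H^0(\Gamma,\cO_\Gamma(u))$ is onto for large $u$. So by Riemann--Roch on $\Gamma$ there are polynomials $\xi_\nu$ with
$$
\xi_\nu\equiv\widehat\xi_\nu\bmod(x,z,w^{\gamma+1}),\qquad\deg\xi_\nu\leq\gamma/d'+O(1),
$$
where the constant depends only on $\Gamma$. Set $G_k=\sum\xi_\nu\partial^\nu f$. For large $T$,
$$
\deg G_k\leq(1+\delta')T+O(1)\leq(1+3\delta')\mu_k\alpha_k.
$$

It suffices now to show that $\ini(G_k)=(\alpha-\alpha',\beta,\gamma)$. Let $\phi$ be the part of $f$ of degree $j$ in $x$. Modulo $(x)^{j-j'+1}$ we have
$$
G_k\equiv\partial_x^{\alpha'}\phi+\sum_{|\rho|=j'}c_\rho\,\partial_x^\rho\phi,\qquad c_\rho\in(z,w^{\gamma+1})\,\CC[[z,w]].
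$$
The first term has initial exponent $(\alpha-\alpha',\beta,\gamma)$. We check that every monomial of the sum is larger. Its exponent has the form $(\alpha''-\rho,\beta''+\beta_0,\gamma''+\gamma_0)$, where $(\alpha'',\beta'',\gamma'')$ occurs in $\phi$, and $\beta_0\neq0$ or $\gamma_0>\gamma$. All comparisons of vectors below are lexicographic.

Since $\beta''\geq\beta$, we may assume $\beta''=\beta$ and $\beta_0=0$. Then $\gamma''+\gamma_0>\gamma$ and $\|\alpha''\|\leq\|\alpha\|$, and we only need $\|\alpha''-\rho\|\leq\|\alpha-\alpha'\|$. Let $k\in J_b$. The vector of the first $l-b$ entries of $\|\alpha''-\rho\|$ is at most that of $\|\alpha\|$, which is also that of $\|\alpha-\alpha'\|$. If these vectors are equal, the inequality still holds: indeed $|\alpha''-\rho|=|\alpha-\alpha'|$, and $\alpha-\alpha'$ has all its remaining weight in $J_b$.
\end{proof}

We now reduce modulo $p$. All our data, including the $G_k$, are defined over a finitely generated subring $R\subset\CC$. After localizing $R$, on every geometric fibre the following hold:
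the $Y_i$ are smooth and irreducible; $I$ specializes to the ideal of $Y$, with the same Hilbert function; the $\cG_b$ are locally free along $\Gamma$; $x,z,w$ are local parameters adapted to the filtration; and the $G_k$ keep their initial exponents. As $R$ is countable, there is a sequence of closed points of $\operatorname{Spec}R$ which eventually lies in each nonempty open set. We work over the algebraic closures of their residue fields, with unchanged notation, and ``$p\to\infty$'' refers to this sequence.

For an ideal $\mathfrak a$, let $\mathfrak a^{[p]}$ be the ideal generated by the $p$-th powers of its elements. Fix a real number $t>0$ and put $T=\lfloor pt\rfloor$. The ring $S$ is free over its subring of $p$-th powers, with basis the monomials $X^\nu$ having all $\nu_i<p$. If $P(i)$ is the number of these monomials of degree $i$, then
$$
\dim(S/I^{[p]})_T=\sum_sP(T-ps)\,h_Y(s),\qquad h^0\big((\cO/\cI^{[p]})(T)\big)=\sum_sP(T-ps)\,h^0(\cO_Y(s)).
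$$
Moreover $p^{-r}P(T-ps)\to B(t-s)$, where $B$ is the $(r+1)$-fold convolution of the characteristic function of $[0,1]$. For a function $\varphi$ on the integers put
$$
\widetilde\varphi(t)=\sum_s\varphi(s)B(t-s).
$$
Let $h'_Y(s)=h^0(Y,\cO_Y(s))$, computed over $\CC$. Using semicontinuity for the second formula, we get
\begin{equation}\label{frob}
\lim_{p\to\infty}\frac{\dim(S/I^{[p]})_T}{p^r}=\widetilde{h_Y}(t),\qquad \liminf_{p\to\infty}\frac{h^0((\cO/\cI^{[p]})(T))}{p^r}\geq\widetilde{h'_Y}(t).
\end{equation}

We shall compare these functions with
$$
\Phi_\mu(t)=\frac1{m!}\int_{[0,\mu_1]\times\dots\times[0,\mu_c]}(t-v_1-\dots-v_c)_+^m\,dv.
$$
The function $\Phi_\mu$ is continuous and nondecreasing. Enlarging the box, or rescaling $v$, one sees that for $t>0$ and $0<\lambda\leq1$
\begin{equation}\label{scale}
0<\Phi_\mu(t)\leq t^r/r!,\qquad\Phi_\mu(\lambda t)\geq\lambda^r\Phi_\mu(t).
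\end{equation}

\begin{lemma}\label{l3}
For every $t>0$ one has $\widetilde{h_Y}(t)\leq\widetilde{h'_Y}(t)\leq\theta\,\Phi_\mu(t)$.
\end{lemma}

\begin{proof}
Fix a rational number $0<\lambda<1$. For $i\in J_b$, the $\mathbf Q$-twisted bundle $\cG_b^*|_\Gamma\langle-\lambda\mu_iH\rangle$ is semistable of positive degree over $\CC$. Hence it is ample \cite[\S6.4]{L}, and it stays ample for large $p$ in our sequence.

For a bundle $\mathcal E$ in characteristic $p$, let $\overline S{}^{\,j}\mathcal E$ be the degree $j$ part of the symmetric algebra modulo the $p$-th powers of local sections of $\mathcal E$. Symmetrization sends a monomial $x^\alpha$ to $\alpha_1!\alpha_2!\cdots$ times the sum of its distinct rearrangements. It therefore embeds $\overline S{}^{\,j}\mathcal E$ as a subbundle of $\mathcal E^{\otimes j}$.

The $\cI$-adic filtration of $\cO/\cI^{[p]}$ has quotients $\overline S{}^{\,j}N^*$, which are locally free on $Y$. So a nonzero section of $(\cO/\cI^{[p]})(T)$ has a nonzero expansion at $y$ in the monomials with all $\alpha_i<p$. Let $(\alpha,\beta,\gamma)$ be its initial exponent. The procedure of Lemma \ref{l1} gives a nonzero section of \eqref{piece}, with $\overline S$ in place of $S$, vanishing to order $\gamma$ at $y$. By symmetrization we obtain a nonzero map
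$$
\bigotimes_b(\cG_b^*|_\Gamma)^{\otimes|\alpha|_b}\longrightarrow\cO_\Gamma(T')(-\gamma y).
$$
Tensor products of nef bundles are nef in every characteristic \cite{Bt}; the $\mathbf Q$-twisted case follows by passing to a finite cover of $\Gamma$. Hence $d'T'-\gamma\geq\lambda d'\sum\mu_i\alpha_i$, and so $\ell(\alpha,\beta,\gamma)\leq T/\lambda$. The number of exponents satisfying this inequality and having all $\alpha_i<p$ is asymptotic to $p^r\theta\,\Phi_\mu(t/\lambda)$. Now use \eqref{frob} and let $\lambda\to1$.
\end{proof}

Let $a_k$ be the least integer such that the differentials of the forms of $I$ of degree $\leq a_k$ generate a subsheaf of $N^*$ of rank $\geq k$. We may choose successively $F_k\in I_{a_k}$ so that $dF_1,\dots,dF_c$ are independent at the general point of $Y$. Any map $\cO_Y(-a)\to N^*$ lands in the step of the Harder--Narasimhan filtration whose rank is the number of $i$ with $\mu_i\leq a$. Therefore $a_k\geq\mu_k$.

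\begin{lemma}\label{l4}
For every $t>0$ one has
\begin{equation}\label{low1}
\widetilde{h_Y}(t)\geq\frac\theta{1+\eta}\,\Phi_\mu(t).
\end{equation}
If moreover $t<a_k$, then
\begin{equation}\label{low2}
\widetilde{h_Y}(t)\geq\frac\theta{1+\eta}\,\big(\Phi_\mu(t)+\Phi_\mu(t-\mu_k)\big).
\end{equation}
\end{lemma}

\begin{proof}
We start with \eqref{low2}, and work in characteristic $p$. Let $\mathfrak a$ be the ideal generated by the forms of $I$ of degree $\leq t$. Then $\mathfrak a^{[p]}$ and $I^{[p]}$ agree in degree $T$. The image of $\mathfrak a$ in $N^*$ has rank $<k$, because this holds over $\CC$.

Let $e_1,\dots,e_c$ be the standard basis of $\NN^c$. Series with $x$-exponents $e_1,\dots,e_k$ have linearly independent images in the completion of $N^*_y$. So there is an index $i\leq k$ such that no element of $\mathfrak a\widehat\cO$ has $x$-exponent $e_i$. None has $x$-exponent $0$ either.

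Every element of $\mathfrak a^{[p]}\widehat\cO$ is a sum $\sum Mf_M^p$, where $f_M\in\mathfrak a\widehat\cO$ and $M$ runs over the monomials in $x,z,w$ with all exponents $<p$. Distinct summands have no monomial in common. Hence no element of $\mathfrak a^{[p]}\widehat\cO$ has its $x$-exponent in the double box
$$
\Delta=\{\alpha\in\NN^c:\ \alpha_i<2p,\ \ \alpha_h<p\text{ for }h\neq i\}.
$$
It follows that $\dim(S/I^{[p]})_T$ is at least the number of initial exponents $(\alpha,\beta,\gamma)$ of $S_T$ with $\alpha\in\Delta$.

To produce such exponents, put $\sigma=1/(1+4c\delta')$ and consider the polynomials
$$
Q=x^\rho G_1^{u_1}\cdots G_c^{u_c},
$$
where $0\leq\rho_h<A_h$ for all $h$, $A_iu_i<2\sigma p$, and $A_hu_h<\sigma p$ for $h\neq i$. Their $x$-exponents $\rho+\sum u_h\alpha^h$ are pairwise distinct, because the $\alpha^h$ form a triangular matrix with diagonal entries $A_h$. By Lemma \ref{l2}, the $h$-th entry of such an exponent is less than
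$$
A_h+A_hu_h+4(c-1)\delta'\sigma p.
$$
So these exponents lie in $\Delta$ for large $p$. If $v_h=\mu_hA_hu_h/(\sigma p)$, then Lemma \ref{l2} also gives $\deg Q\leq p\sum v_h+O(1)$.

For each $s$, the space $S_s$ has $h_Y(s)$ initial exponents with $\alpha=0$, and $h_Y(s)\sim ds^m/m!$. Multiplying by $Q$, we get $h_Y(T-\deg Q)$ initial exponents of $S_T$ whose $\alpha$ is the $x$-exponent of $Q$. Now sum over all $Q$. The point $v$ ranges over the box $\prod[0,\mu_h]$ with its $i$-th side doubled, and there are $(\sigma p)^c/(\mu_1\cdots\mu_c)$ pairs $(\rho,u)$ per unit volume. Passing to the limit in these Riemann sums and using \eqref{frob}, we find
$$
\widetilde{h_Y}(t)\geq\theta\sigma^c\big(\Phi_\mu(t)+\Phi_\mu(t-\mu_i)\big)
$$
for some $i\leq k$ (one which occurs for infinitely many members of the sequence). Since $\mu_i\leq\mu_k$, letting $\delta'\to\delta$ gives \eqref{low2}.

For \eqref{low1} one repeats the argument without doubling any side. In that case one only needs that no element of $I\widehat\cO$ has $x$-exponent $0$.
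\end{proof}

We can now finish the proof of Proposition \ref{p1}. If $\mu_k<t<a_k$, then Lemma \ref{l3} and \eqref{low2} give $\Phi_\mu(t-\mu_k)\leq\eta\,\Phi_\mu(t)$. By \eqref{scale} this implies $(1-\mu_k/t)^r\leq\eta$. Hence $a_k\leq\mu_k/(1-\eta^{1/r})$, which is $(ii)$.

If $\theta=1$, then $\eta=0$, so $a_k=\mu_k$ and $a_1\cdots a_c=d$. By the refined B\'ezout theorem, $Y$ is the only component of $F_1\cap\dots\cap F_c$. This scheme is then a generically reduced complete intersection, so it equals $Y$. Conversely, a complete intersection has $N=\bigoplus\cO_Y(a_k)$ and $\theta=1$. This proves $(i)$.

For $(iii)$, define $\Phi_a$ like $\Phi_\mu$, with $a_k$ in place of $\mu_k$. Lemma \ref{l3} and \eqref{low1}, applied to a smooth complete intersection, give $\widetilde{h_a}=\Phi_a$. Also $\Phi_\mu\leq\Phi_a\leq\prod(a_k/\mu_k)\,\Phi_\mu$. Let $\varphi$ be either $h_Y$ or $h'_Y$, and let $0<\tau<1$. By \eqref{ak}, Lemma \ref{l3} and \eqref{low1}, if $\theta$ is close enough to $1$ in terms of $r$ and $\tau$, then
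\begin{equation}\label{close}
|\widetilde\varphi(t)-\Phi_a(t)|\leq\tau\,\Phi_a(t)\qquad\text{for all }t>0.
\end{equation}

It remains to undo the convolution with $B$. This function is supported on $[0,r+1]$, its integer translates add up to $1$, and $B(0)=0$, $B(1)=1/r!$. Since $\varphi$ is nondecreasing, $\widetilde\varphi(s)\leq\varphi(s)\leq\widetilde\varphi(s+r+1)$, and the same holds for $h_a$. So \eqref{scale} and \eqref{close} give, for $s\geq1$,
$$
(1-\tau)\Big(1+\frac{r+1}s\Big)^{-r}\leq\frac{\varphi(s)}{h_a(s)}\leq(1+\tau)\Big(1+\frac{r+1}s\Big)^r.
$$
Choose an integer $s_0$, and then $\tau<s_0^{-r}$, depending only on $r$ and $\eps$, so that both bounds lie in $[1-\eps,1+\eps]$ for $s\geq s_0$. For $s<s_0$ we claim that $\varphi(s)=h_a(s)$. Both functions vanish for $s<0$. If $s<s_0$ were the least integer where they differ, then
$$
\frac1{r!}\leq|\varphi(s)-h_a(s)|\,B(1)=|\widetilde\varphi(s+1)-\Phi_a(s+1)|\leq\frac{\tau s_0^r}{r!},
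$$
a contradiction. Proposition \ref{p1} is proved.

\bigskip

Finally we prove Proposition \ref{p2}.

Let $N$ be the normal bundle of $X$ and let $j=\lfloor n/c\rfloor$. Since $N$ is globally generated, $N^*$ is a subbundle of a trivial bundle $W\otimes\cO_X$, and we may assume $\dim W\geq j+c$. Let $\mathbf F$ be the variety of flags $U_1\subset\dots\subset U_c\subset W$ with $\dim U_k=k$. Put $M_k=c_1(U_k^*)$, $\lambda_k=1/\mu_k$ and $\lambda_{c+1}=0$. The class
$$
D=\sum_{k=1}^c(\lambda_k-\lambda_{k+1})M_k
$$
is nef on $\mathbf F$.

Refine the Harder--Narasimhan filtration of $N^*$ to a complete flag at the generic point of $X$. This gives a birational morphism $\pi:X'\to X$, with $X'$ smooth and projective, and a morphism $\psi:X'\to\mathbf F$ with $\psi^*U_c=\pi^*N^*$. We write $H$ also for $\pi^*H$. If $\lambda_k\neq\lambda_{k+1}$, then $k$ is the rank of a step of the filtration, and this step is a subbundle outside codimension two. For such $k$ we have $\psi^*M_k\cdot H^{n-1}=d(\mu_1+\dots+\mu_k)$. Therefore $\psi^*D\cdot H^{n-1}=d\sum\lambda_k\mu_k=cd$. The inequalities of Hodge type for nef classes \cite[\S1.6]{L} give
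\begin{equation}\label{hodge}
(\psi^*D)^{jc}\cdot H^{n-jc}\leq c^{jc}d.
\end{equation}

We bound the same number from below. Fix a basis of $W$, and let $W_i$ be the span of its first $i$ vectors. The Schubert variety
$$
\Omega=\{U_\bullet:\ U_k\subset W_{j+k}\text{ for all }k\}
$$
is a tower of $\PP^j$-bundles, of dimension $jc$. The class $c_c(U_c^*)^j$ is represented by the Schubert variety $\{U_c\subset W'\}$, where $W'$ is a general subspace of codimension $j$. The two varieties meet in the single flag $U_k=W_{j+k}\cap W'$, so their classes are dual to each other in the Schubert basis. Hence the coefficient of $c_c(U_c^*)^j$ in the Schubert expansion of $D^{jc}$ is $D^{jc}\cdot\Omega$.

All the other coefficients are nonnegative, since $D$ is nef. By Kleiman's transversality theorem \cite{K}, every Schubert class pulls back to an effective class on $X'$. Furthermore $c_c(N)=dH^c$ by the self-intersection formula. We conclude that
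\begin{equation}\label{schub}
(\psi^*D)^{jc}\cdot H^{n-jc}\geq(D^{jc}\cdot\Omega)\,c_c(N)^j\cdot H^{n-jc}=(D^{jc}\cdot\Omega)\,d^{j+1}.
\end{equation}

To estimate $D^{jc}\cdot\Omega$, we count standard monomials. Let $K$ be a positive integer such that all $K\lambda_k$ are integers. Consider the semistandard tableaux whose $k$-th row has $K\lambda_k$ boxes and entries $\leq j+k$. A column of length $k$ defines a Pl\"ucker coordinate of $U_k$, and the product over all columns is a section of $KD$.

These sections are linearly independent on $\Omega$. To see this, let $U_k$ be spanned by the first $k$ rows of a matrix $(y_{ki})$, where $y_{ki}=0$ for $i>j+k$ and the other entries are indeterminates. In the lexicographic order with $y_{11}>y_{12}>\dots>y_{21}>\cdots$, the leading monomial of each minor involved is its diagonal. So the leading monomial of the product determines the tableau.

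Encode a tableau by the numbers $\zeta_{ki}$ of entries $<k+i$ in its $k$-th row, for $1\leq i\leq j$. The tableaux then correspond to the integer points of $K\Pi(\lambda)$, where $\Pi(\lambda)\subset\mathbf R^{jc}$ is the polytope
$$
0\leq\zeta_{k1}\leq\dots\leq\zeta_{kj}\leq\lambda_k,\qquad\zeta_{k+1,i}\leq\zeta_{ki}.
$$
As $D$ is nef, asymptotic Riemann--Roch gives $D^{jc}\cdot\Omega\geq(jc)!\vol\Pi(\lambda)$. Since $\lambda_1\geq\dots\geq\lambda_c$, multiplying the $k$-th row by $\lambda_k$ maps $\Pi(1,\dots,1)$ into $\Pi(\lambda)$. The polytope $\Pi(1,\dots,1)$ is a union of simplices of volume $1/(jc)!$, one for each standard tableau on the $c\times j$ rectangle. By the hook formula their number is
$$
f=\frac{(jc)!}{(j!)^c}\prod_{i=0}^{c-1}\binom{j+i}i^{-1}.
$$
Thus $D^{jc}\cdot\Omega\geq f\,(\lambda_1\cdots\lambda_c)^j$. Together with \eqref{hodge} and \eqref{schub} this yields
$$
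\theta(X)^j\leq c^{jc}/f.
$$

The number $(jc)!/(j!)^c$ is the largest term in the multinomial expansion of $c^{jc}$, which has at most $(jc+1)^{c-1}$ terms. Also $\binom{j+i}i\leq(j+1)^i$. Hence $c^{jc}/f\leq(n+1)^{c^2}$. Since $j\geq n/(2c)$, Proposition \ref{p2} follows.

\bigskip

\noindent{\bf Remark.} $(i)$ Let $0<\eps\leq1$ and $r=c+\max\{m,2c\}$. Properties $(i)$ and $(iii)$ of Theorem B hold as soon as
$$
\frac n{\log(n+1)}\geq2c^3(8c^2)^r\Big(\frac{2c}\eps\Big)^{r^2}.
$$
Indeed $\delta^r\leq\log\theta$, so Proposition \ref{p2} gives $8c^2\delta\leq(\eps/2c)^r$. Then $\eta\leq e^{4c^2\delta}-1\leq(\eps/2c)^r$, and $(1-\eta^{1/r})^{-c}\leq1+\eps$. So for fixed $c$ and $m$ the error decays at least like a negative power of $n$. We have made no attempt to optimize the exponent.

\smallskip
$(ii)$ Some lower bound on $n$ is necessary in Theorem B. The maximal minors of a general $s\times(s+1)$ matrix of linear forms define a smooth threefold in $\PP^5$ of degree $d=s(s+1)/2$. Its curve section lies on no surface of degree $<s$, so $a_1a_2/d\geq2s/(s+1)$.

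On the other hand, properties $(i)$ and $(iii)$ only involve general linear sections. They therefore hold for every integral variety $X$ of codimension $c$ and dimension $\geq n_0$ whose singular locus has codimension $>n_0$ in $X$. In other words, if the curve section of a variety of large dimension is far from a complete intersection, then the variety is singular in a codimension which is bounded independently of the degree.

\smallskip
$(iii)$ When $c=2$, the form $F_1$ is irreducible by the minimality of $a_1$, and it does not divide $F_2$. So $Y$ is linked by a complete intersection to a scheme of degree at most $\eps d$. For $c\geq3$ our argument bounds the degrees of the residual components, but it does not exclude that some of them have dimension greater than $m$. Nor does it lift the hypersurfaces $F_k$ from $Y$ to $X$.

By Proposition \ref{p1}, Hartshorne's conjecture is equivalent to the equality $\theta(X)=1$ for $n>2c$. What we have shown is that $\theta(X)$ tends to $1$ as $n\to\infty$, uniformly over all smooth varieties of codimension $c$.

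\end{document}
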